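\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=1.3in,right=1.3in,top=1.2in,bottom=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\sph}{\mathbb S}
\newcommand{\M}{\mathscr M}
\newcommand{\wt}{\widetilde}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ind}{\operatorname{Ind}}

\begin{document}

\title[$\ell^p$-cohomology and Euler characteristic]{$\ell^p$-cohomology and Euler characteristic for $\ell^q$-coarsely embeddable groups}
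\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a regular cover of a finite complex with nonzero Euler characteristic has nonzero $\ell^p$-cohomology for every $p\in(1,\infty)$, provided that the covering group coarsely embeds into some $\ell^q$ or is the fundamental group of a nonpositively curved finite complex.
\end{abstract}
\maketitle

\section{Introduction}

Index theory on covering spaces uses the topology of a compact space to produce solutions of equations on a noncompact one. The basic instance is the $L^2$-index theorem of Atiyah \cite{Atiyah} and its combinatorial version \cite{Dodziuk}. If $\wt X$ is a regular cover of a finite complex $X$, then the Euler characteristic $\chi(X)$ is the alternating sum of the von Neumann dimensions of the reduced $\ell^2$-cohomology of $\wt X$. Hence the $\ell^2$-cohomology cannot vanish in all degrees when $\chi(X)\neq0$. This is the first positive case of the zero-in-the-spectrum question \cite{Lott}. Without a topological hypothesis, vanishing in all degrees does occur \cite{FW}.

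For $p\in(1,\infty)$, the $p$-summable cellular cochains of $\wt X$ form a complex of Banach spaces. Its cohomology $\ell^pH^*(\wt X)=\ker d/\operatorname{im}d$ is the \emph{$\ell^p$-cohomology} of $\wt X$. Dividing by the closure of $\operatorname{im}d$ gives the reduced version. These spaces are among the main analytic invariants of large scale geometry, see \cite[Section 8]{Gromov93} and \cite{PansuSurvey}. Gromov raised the problem of finding a substitute for von Neumann dimension when $p\ne2$ \cite{Gromov99}. Such dimensions were constructed for amenable groups by Gournay \cite{Gournay} and for sofic groups by Hayes \cite{Hayes}.

However, no dimension can express $\chi(X)$ in terms of $\ell^p$-cohomology. Let $X$ be a closed hyperbolic $4$-manifold, so that $\chi(X)>0$, and let $\wt X$ be its universal cover. By the computations of Pansu \cite{Pansu,PansuSurvey}, for $p>3$ the only nonzero group $\ell^pH^k(\wt X)$ has the odd degree $k=1$. For $p=3$ the reduced cohomology vanishes in every degree, although the unreduced cohomology does not. The part of Atiyah's theorem that may survive for all exponents is therefore the following.

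\begin{question}\label{q:main}
Let $\wt X$ be a regular cover of a finite CW complex $X$ with $\chi(X)\neq0$. Is $\ell^pH^*(\wt X)$ nonzero for every $p\in(1,\infty)$?
\end{question}

For nonamenable groups and $p\ne 2$, the nonvanishing theorems that we know rest on the geometry of particular spaces, and concern particular degrees and ranges of exponents. For example, nonelementary hyperbolic groups have nonzero cohomology in degree one for large $p$ \cite{Gromov93,BP}, and the results of Bourdon and R\'emy \cite{BR} give nonzero cohomology of semisimple Lie groups in the degree equal to the rank for large $p$. To our knowledge, Question \ref{q:main} was open even for hyperbolic groups and for closed manifolds of nonpositive curvature. We answer it in these cases and in many others.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a countable group satisfying one of the following conditions.
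\begin{enumerate}
\item[(a)] $\Gamma$ coarsely embeds into $\ell^q$ for some $q\in[1,\infty)$.
\item[(b)] $\Gamma$ is the fundamental group of a finite simplicial complex that carries a locally $\mathrm{CAT}(0)$ metric.
\end{enumerate}
Let $\wt X\to X$ be a regular cover of a finite CW complex with covering group $\Gamma$. If $\chi(X)\neq0$, then for every $p\in(1,\infty)$ there is a degree $k$ with $\ell^pH^k(\wt X)\neq0$.
\end{theorem}

The complex $X$ need not be aspherical, $\Gamma$ may have torsion, and there is no relation between $p$ and $q$. Condition (a) holds for all exact groups \cite{Yu,Ozawa}, and so for amenable groups, hyperbolic groups \cite{Roe}, linear groups \cite{GHW}, mapping class groups \cite{Ham} and $\mathrm{Out}(F_n)$ \cite{BGH}. The example above shows that the conclusion cannot be strengthened to reduced cohomology. We do not know whether the hypothesis on $\Gamma$ can be removed, so Question \ref{q:main} remains open for arbitrary groups.

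\begin{corollary}\label{cor:main}
Let $p\in(1,\infty)$.
\begin{enumerate}
\item The universal cover of a closed nonpositively curved manifold with nonzero Euler characteristic has nonzero $L^p$-de Rham cohomology. The same holds for every symmetric space $G/K$ of noncompact type with $\operatorname{rank}_\C G=\operatorname{rank}K$, and in particular for every bounded symmetric domain.
\item We have $H^*(\Gamma,\ell^p(\Gamma))\neq0$ if $\Gamma$ is the mapping class group of a closed surface of genus at least $2$, or $\mathrm{Out}(F_n)$ with $n\geq2$, or a torsion-free hyperbolic group with $\chi(\Gamma)\ne0$.
\end{enumerate}
\end{corollary}

Theorem \ref{thm:main} is a special case of an index theorem for complexes of convolution operators. Let $F^p_\lambda(\Gamma)$ be the norm closure of $\C\Gamma$, acting on $\ell^p(\Gamma)$ by left convolution.

\begin{theorem}\label{thm:complex}
Let $\Gamma$ satisfy \textup{(a)} or \textup{(b)}, and let $p\in(1,\infty)$. If
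\begin{equation}\label{eq:complex}
0\longrightarrow \ell^p(\Gamma)^{r_0}\xrightarrow{\ d\ }\ell^p(\Gamma)^{r_1}\xrightarrow{\ d\ }\cdots\xrightarrow{\ d\ }\ell^p(\Gamma)^{r_m}\longrightarrow0
\end{equation}
is an exact sequence whose maps are matrices over $F^p_\lambda(\Gamma)$, then $\sum_k(-1)^kr_k=0$.
\end{theorem}

If \eqref{eq:complex} had a contracting homotopy over $F^p_\lambda(\Gamma)$, the canonical trace would give the conclusion at once. The difficulty is that an exact sequence of Banach spaces need not split. For this reason, results on the $K$-theory of $F^p_\lambda(\Gamma)$, such as those of \cite{LiaoYu}, do not apply.

Our strategy comes from the proof of the $\ell^p$-coarse Baum--Connes conjecture for $\ell^q$-coarsely embeddable spaces by Wang, Xie, Yu and Zhu \cite{WXYZ}. Following Kasparov and Yu \cite{KY}, they use the Mazur map to obtain Bott elements whose variation is bounded independently of the dimension. They then twist operators on $\ell^p$ by these Hilbert space objects, and control the resulting mixed $\ell^p$-$\ell^2$ norms by a Marcinkiewicz--Zygmund inequality. We twist the complex \eqref{eq:complex} in the same way. Two further steps are needed. First, exactness also passes to the mixed norms, with a constant independent of the dimension (Lemma \ref{lem:MZ}). Second, the missing linear homotopy can be replaced by a nonlinear homogeneous one, which is still enough to compare Chern classes (Proposition \ref{prop:BU}). The second step is a parametrized Borsuk--Ulam argument in the sense of Dold \cite{Dold}. Borsuk's theorem is a classical tool in the stability theory of the numerical index on Banach spaces; for complexes see Ambrozie \cite{Ambrozie}.

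The rest of the paper has two parts. Section \ref{sec:bott} contains the geometry, and constructs the Bott elements for groups satisfying (a) or (b). Section \ref{sec:lp} contains the analysis on $\ell^p$-spaces and the proofs of the results stated above.

\section{Bott families for coarsely embeddable groups}\label{sec:bott}

In this section, we isolate the one property of $\Gamma$ that the proof uses, and verify it under either hypothesis. Homology and cohomology have rational coefficients. We write $\sph^M$ for the unit sphere of $\R^{M+1}$, with the Euclidean distance, and $*$ for its south pole. Principal $\Gamma$-bundles carry left actions and need not be connected.

\begin{definition}\label{def:bott}
Let $S\subset\Gamma$ be finite and $\varepsilon>0$. An \emph{$(S,\varepsilon)$-Bott family} consists of a closed oriented smooth manifold $T$ of even dimension $M>0$, a principal $\Gamma$-bundle $\wt T\to T$, and a continuous map $F\colon\wt T\to\sph^M$ such that
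\begin{enumerate}
\item $F=*$ outside a compact set,
\item $\deg F\neq0$, and
\item $|F(sx)-F(x)|\leq\varepsilon$ for all $s\in S$ and $x\in\wt T$.
\end{enumerate}
We say that $\Gamma$ \emph{admits Bott families} if one exists for every $S$ and $\varepsilon$.
\end{definition}

It is enough to find such data on a compact oriented manifold with boundary, with $F=*$ over the boundary. Indeed, we can pass to the double and extend $F$ by $*$ over the second half.

The aim of this section is the following theorem.

\begin{theorem}\label{thm:bott}
A countable group satisfying \textup{(a)} or \textup{(b)} admits Bott families.
\end{theorem}

Definition \ref{def:bott} is a variant of the Lipschitz cohomology of Connes, Gromov and Moscovici \cite{CGM}. Theorem \ref{thm:bott} is a geometric form of the descent arguments used for the Novikov conjecture in \cite{CGM,STY,KY}, and is related to Dranishnikov's stable hypersphericity of manifolds that embed into Hilbert space \cite{Dra}. We give a direct proof of the form that we need.

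\subsection{The $\ell^q$-Bott map}
We begin with the dimension-free estimate on which \cite{KY,WXYZ} are based.

\begin{lemma}\label{lem:mazur}
Let $q\geq2$, and let $E=\R^M$ carry the $\ell^q$-norm. There is a $\pi q$-Lipschitz map $b\colon E\to\sph^M$ that equals $*$ outside the open unit ball and maps this ball homeomorphically onto $\sph^M\setminus\{*\}$.
\end{lemma}

\begin{proof}
The Mazur map $\mu(v)=(\operatorname{sign}(v_i)|v_i|^{q/2})_i$ is a homeomorphism from the unit ball of $E$ onto the Euclidean unit ball. By the mean value theorem,
\[
|\mu(v)_i-\mu(w)_i|\leq\frac q2\bigl(|v_i|^{q/2-1}+|w_i|^{q/2-1}\bigr)|v_i-w_i|.
\]
H\"older's inequality gives $\|\mu(v)-\mu(w)\|_2\leq q\|v-w\|_q$ on the unit ball. The map
\[
\kappa(x)=\Bigl(\sin(\pi|x|)\frac{x}{|x|},\ \cos(\pi|x|)\Bigr)
\]
from the Euclidean unit ball to $\sph^M$ is $\pi$-Lipschitz and collapses the boundary to $*$. Take $b=\kappa\circ\mu$ on the unit ball and $b=*$ elsewhere. The Lipschitz bound extends to $E$, since a segment leaving the ball crosses its boundary.
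\end{proof}

\subsection{A cohomology class associated with the Rips complex}
Let $\Lambda\subset\Gamma$ be a finite symmetric set containing the identity $e$. The Rips complex $P_\Lambda$ has vertex set $\Gamma$, and $\gamma_0,\dots,\gamma_k$ span a simplex if $\gamma_i^{-1}\gamma_j\in\Lambda$ for all $i,j$. Left multiplication is a proper and cocompact action on $P_\Lambda$. For a principal $\Gamma$-bundle $\wt Y\to Y$, we set
\[
Z=(\wt Y\times P_\Lambda)/\Gamma,\qquad j\colon\wt Y\to Z,\quad j(y)=[y,e].
\]
The map $j$ is a closed embedding. The next lemma provides a substitute for the class of the diagonal, which is valid in the presence of torsion.

\begin{lemma}\label{lem:rips}
There exist an open regular neighborhood $Y\subset\R^n$ of a finite polyhedron $Y_0$, a principal $\Gamma$-bundle $\wt Y\to Y$, and a class $\alpha\in H^n_c(Z)$ such that $\langle j^*\alpha,[\wt Y]\rangle\neq0$.
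\end{lemma}

\begin{proof}
Let $A^*$ be the complex of finitely supported simplicial cochains on $P_\Lambda$. Since the stabilizers are finite, it is a finite complex of projective $\Q\Gamma$-modules. For a free $\Gamma$-complex $\wt Y$, put
\[
\mathcal H(\wt Y)=H_0\bigl(C_*(\wt Y)\otimes_\Gamma A^*\bigr),
\]
where $C_k\otimes A^l$ has degree $k-l$. The augmentation $C_0\to\Q$ and the sum of values $A^0\to\Q$ induce a natural homomorphism $\epsilon\colon\mathcal H(\wt Y)\to\Q$.

By projectivity, $\mathcal H(E\Gamma)$ is the zeroth cohomology of the complex of coinvariants of $A^*$. Summation over $\Gamma$ identifies this with the complex of invariant cochains on $P_\Lambda$. The constant function $1$ is an invariant cocycle. It corresponds to the characteristic function of the vertex $e$, so $\epsilon$ takes the value $1$ on its class. A cycle involves only finitely many cells. Hence $\epsilon$ is nonzero on $\mathcal H(\wt Y_0)$ for some finite subcomplex $Y_0$ of a simplicial model of $B\Gamma$.

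Embed $Y_0$ in some $\R^n$, take a triangulated open regular neighborhood $Y$, and pull the bundle back by the retraction $Y\to Y_0$. Poincar\'e duality is a $\Q\Gamma$-chain equivalence $C_c^{n-*}(\wt Y)\simeq C_*(\wt Y)$, under which evaluation on $[\wt Y]$ corresponds to the augmentation. Moreover, $C^*_c(\wt Y)\otimes_\Gamma A^*$ is the complex of finitely supported cellular cochains on $Z$. Therefore
\[
H^n_c(Z)\cong\mathcal H(\wt Y)\cong\mathcal H(\wt Y_0).
\]
For $c\in C^n_c(\wt Y)$ and $a\in A^0$, we have
\[
\langle j^*(c\otimes a),[\wt Y]\rangle=\langle c,[\wt Y]\rangle\sum_{\gamma\in\Gamma}a(\gamma),
\]
and $j^*$ annihilates the other bidegrees. Thus $\epsilon$ corresponds to the functional $\alpha\mapsto\langle j^*\alpha,[\wt Y]\rangle$, which is therefore nonzero.
\end{proof}

\subsection{Groups that coarsely embed into $\ell^q$}
We use a proper right-invariant metric on $\Gamma$; inversion exchanges the left and right conventions. A coarse embedding is then a map $\varphi\colon\Gamma\to\ell^q$ such that $\sup_g\|\varphi(sg)-\varphi(g)\|<\infty$ for every $s\in\Gamma$, and the set
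\[
\Lambda_r=\Bigl\{\gamma\in\Gamma:\ \inf_{g\in\Gamma}\|\varphi(\gamma g)-\varphi(g)\|<r\Bigr\}
\]
is finite for every $r>0$.

\begin{proof}[Proof of Theorem \ref{thm:bott} in case \textup{(a)}]
For $q\leq2$ the space $\ell^q$ coarsely embeds into $\ell^2$ \cite{Nowak}, so we may assume that $q\geq2$. After a bounded perturbation, every $\varphi(g)$ is finitely supported. Fix $S$ and $\varepsilon$, and rescale $\varphi$ so that
\[
\|\varphi(sg)-\varphi(g)\|\leq\eta:=\min\{1,\varepsilon/(\pi q)\}\qquad(s\in S,\ g\in\Gamma).
\]
Apply Lemma \ref{lem:rips} to $\Lambda=\Lambda_4$, and let $Y_0$, $Y$ and $\alpha$ be the resulting data.

\smallskip
\emph{Step 1: extending the embedding to $\wt Y$.}
Choose a finite partition of unity $(\theta_i)_{i\in I}$ on $Y_0$ such that the bundle has a section over a neighborhood of the support of each $\theta_i$. Pull these data back to $Y$, and regard $\theta_i$ as a function on $\wt Y$. Over the domain of the $i$th section, each $y\in\wt Y$ is the translate of that section by a unique $g_i(y)\in\Gamma$. The function $g_i$ is locally constant, and $g_i(\gamma y)=\gamma g_i(y)$. Define a continuous map
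\[
\Phi\colon\wt Y\to V:=\ell^q(I\times\N),\qquad \Phi(y)=\bigl(\theta_i(y)^{1/q}\varphi(g_i(y))\bigr)_{i\in I}.
\]
The number $\|\Phi(\gamma y)-\Phi(y)\|^q$ is a convex combination of numbers of the form $\|\varphi(\gamma g)-\varphi(g)\|^q$. Hence
\begin{equation}\label{eq:Phi}
\|\Phi(sy)-\Phi(y)\|\leq\eta\quad(s\in S),\qquad \|\Phi(\gamma y)-\Phi(y)\|\geq4\quad(\gamma\notin\Lambda).
\end{equation}
The map $\Phi$ factors through $\wt Y_0$, on which it is proper. Indeed, if $\|\Phi(y)\|\leq R$ and $\theta_i(y)\geq1/|I|$, then $g_i(y)$ belongs to a finite set depending only on $R$. Consequently:
\begin{equation}\label{eq:proper}
\parbox{0.84\textwidth}{for each $R$, the set $\{y:\|\Phi(y)\|\leq R\}$ projects properly to $Y$, and $\Phi$ maps it into a finite dimensional coordinate subspace of $V$.}
\end{equation}

\smallskip
\emph{Step 2: a map back to the Rips complex.}
Let $\Gamma$ act on $\wt Y\times V$ through the first factor, and set
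\[
f_\gamma(y,v)=\max\{0,\ 2-\|v-\Phi(\gamma^{-1}y)\|\}.
\]
By \eqref{eq:proper}, this family of functions is locally finite. Let $O$ be the open invariant set on which some $f_\gamma$ is positive. If $f_\gamma$ and $f_{\gamma'}$ are positive at the same point, then $\gamma^{-1}\gamma'\in\Lambda$ by \eqref{eq:Phi}. So the normalized $f_\gamma$ are the barycentric coordinates of an equivariant map $\psi\colon O\to P_\Lambda$. It induces
\[
\Psi\colon O/\Gamma\to Z,\qquad \Psi[y,v]=[y,\psi(y,v)].
\]
Represent $\alpha$ by a class in $H^n(Z,Z\setminus L)$, where $L$ is compact. Choose a compact set $L_1\subset\wt Y$ and a finite subcomplex $L_2\subset P_\Lambda$ such that $L$ lies in the image of $L_1\times L_2$. Each point of $\Psi^{-1}(L)$ has a representative $(y,v)$ with $y\in L_1$ and $\|v-\Phi(\gamma^{-1}y)\|<2$ for a vertex $\gamma$ of $L_2$. Thus there are a compact set $L_Y\subset Y$ and $\rho>0$ with
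\begin{equation}\label{eq:bounded}
\Psi^{-1}(L)\subset L_Y\times\{v\in V:\|v\|\leq\rho\}.
\end{equation}

\smallskip
\emph{Step 3: the map to a sphere.}
By \eqref{eq:proper}, there is a coordinate subspace $E\subset V$ of even dimension $M>0$ that contains $\Phi(y)$ whenever $\|\Phi(y)\|\leq\rho+3$. Let $B$ be the open ball of radius $\rho+1$ in $E$, and put $\Omega=Y\times B$ and $\wt\Omega=\wt Y\times B$. With $b$ as in Lemma \ref{lem:mazur}, define $F_0\colon\wt\Omega\to\sph^M$ by
\[
F_0(y,v)=\begin{cases}b(v-\Phi(y))&\text{if }\|\Phi(y)\|\leq\rho+3,\\ *&\text{otherwise.}\end{cases}
\]
We have $F_0(y,v)=*$ as soon as $\|\Phi(y)\|\geq\rho+2$, so $F_0$ is continuous. Let $s\in S$. If one of $F_0(y,v)$ and $F_0(sy,v)$ is different from $*$, then both are given by the first formula, because $\eta\leq1$. Hence in all cases
\begin{equation}\label{eq:slow}
|F_0(sy,v)-F_0(y,v)|\leq\pi q\eta\leq\varepsilon.
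\end{equation}

The map $F_0$ equals $*$ outside the closed set
\[
A'=\{(y,v)\in\wt\Omega:\|v-\Phi(y)\|\leq1\}.
\]
By \eqref{eq:proper}, the projection $A'\to\Omega$ is proper. Its image $A$ is therefore closed, and it lies in the open set $U=\Omega\cap(O/\Gamma)$. Let $u$ be the generator of $H^M(\sph^M,*)$. Summing the cocycle $F_0^*u$ over the lifts of each singular simplex gives a class
\[
\tau\in H^M(\Omega,\Omega\setminus A).
\]
These sums are finite, since only finitely many lifts of a simplex meet $A'$.

\smallskip
\emph{Step 4: the class $\tau$ is nonzero.}
Let $K=\Omega\cap\Psi^{-1}(L)$, a closed subset of $U$, and let $a\in H^n(U,U\setminus K)$ be the restriction of $\Psi^*\alpha$. The set $A\cap K$ is closed in $\Omega$, hence compact by \eqref{eq:bounded}. We may therefore evaluate $\tau\smile a$ on the fundamental class of the $(n+M)$-manifold $U$. By the definition of $\tau$,
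\[
\langle\tau\smile a,[U]\rangle=\langle F_0^*u\smile\wt a,[\wt U]\rangle,
\]
where $\wt U\subset\wt\Omega$ is the preimage of $U$ and $\wt a$ is the lift of $a$. The change of coordinates $(y,v)\mapsto(y,v-\Phi(y))$ shows that $F_0^*u$ is, up to sign, the Thom class of the graph
\[
G=\{(y,\Phi(y)):\|\Phi(y)\|<\rho+1\}\subset\wt U.
\]
So the last number equals $\pm\langle\wt a|_G,[G]\rangle$.

Now define $j'\colon\wt Y\to Z$ by $j'(y)=\Psi[y,\Phi(y)]$. This makes sense for every $y$, since $f_e(y,\Phi(y))=2$. For the same reason, $\psi(y,\Phi(y))$ lies in a simplex containing the vertex $e$. The linear homotopy from $\psi(y,\Phi(y))$ to $e$ stays in the star of $e$, which is compact. It follows that $j'$ is properly homotopic to $j$. Moreover, $j'(y)\in L$ implies $\|\Phi(y)\|\leq\rho$ by \eqref{eq:bounded}. We conclude that
\[
\langle\wt a|_G,[G]\rangle=\langle (j')^*\alpha,[\wt Y]\rangle=\langle j^*\alpha,[\wt Y]\rangle\neq0,
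\]
and so $\tau\neq0$.

\smallskip
\emph{Step 5: conclusion.}
There is a class in $H_M(\Omega,\Omega\setminus A)$ on which $\tau$ does not vanish. By the relative form of Thom's theorem \cite{CF}, a nonzero multiple of this class is represented by a map $(T,\partial T)\to(\Omega,\Omega\setminus A)$ from a compact oriented smooth $M$-manifold. Pull the bundle $\wt\Omega$ and the map $F_0$ back to $T$. The resulting map $F\colon\wt T\to\sph^M$ equals $*$ over $\partial T$ and outside a compact set. Its degree is $\langle\tau,[T]\rangle\neq0$, and it satisfies condition (3) of Definition \ref{def:bott} by \eqref{eq:slow}. The double of $T$ carries an $(S,\varepsilon)$-Bott family.
\end{proof}

\subsection{Nonpositively curved complexes}
In case (b), contraction along geodesics takes the place of the Mazur map. The facts about $\mathrm{CAT}(0)$ spaces used below can be found in \cite[Chapters II.2 and II.4]{BH}.

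\begin{proof}[Proof of Theorem \ref{thm:bott} in case \textup{(b)}]
Let $\Gamma=\pi_1(K)$, and let $\varpi\colon\wt K\to K$ be the universal cover. The space $\wt K$ is a proper $\mathrm{CAT}(0)$ space, whose metric we denote by $d$. Choose $\delta>0$ such that $d(a,\gamma a)>\delta$ for all $a\in\wt K$ and $\gamma\neq e$. Embed $K$ in $\R^M$ with $M>0$ even. Let $T\subset\R^M$ be a compact smooth neighborhood of $K$ with a retraction $r\colon T\to K$, and put
\[
\wt T=\{(y,a)\in T\times\wt K:r(y)=\varpi(a)\}.
\]
For $a,o\in\wt K$ and $t\in(0,1]$, let $c_t(a,o)$ be the point of the geodesic from $a$ to $o$ at distance $\min\{\delta,t\,d(a,o)\}$ from $a$. The metric is convex, and the projection onto a closed ball is $1$-Lipschitz. Hence
\begin{equation}\label{eq:cat}
d(c_t(a,o),c_t(a,o'))\leq t\,d(o,o').
\end{equation}
Fix $o$, and define $f_t\colon\wt T\to\R^M$ by $f_t(y,a)=y-\varpi(c_t(a,o))$.

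Suppose that $(y,a)\in\wt T$, $d(a,a')\leq\delta$ and $y=\varpi(a')$. Then $y\in K$, so $\varpi(a)=r(y)=\varpi(a')$, and $a=a'$ by the choice of $\delta$. Two consequences follow. First, the only zero of $f_t$ is $(\varpi(o),o)$. Second, by cocompactness there is $c>0$, independent of $t$, such that $|f_t(y,a)|\geq c$ whenever $t\,d(a,o)\geq\delta$. After decreasing $c$, the same bound holds for $y\in\partial T$.

Set $F_t=b(f_t/c)$, where $b$ is the map of Lemma \ref{lem:mazur} for $q=2$. Then $F_t=*$ over $\partial T$ and outside a compact set, and $\deg F_t$ does not depend on $t$. Near its zero, $f_1(y,a)=y-\varpi(o)$, so this degree is $\pm1$. Finally,
\[
f_t(y,sa)=y-\varpi(c_t(a,s^{-1}o)).
\]
Since $\varpi\colon\wt K\to\R^M$ is uniformly continuous, \eqref{eq:cat} gives condition (3) of Definition \ref{def:bott} for small $t$. It remains to double $T$.
\end{proof}

\section{$\ell^p$-acyclic complexes and the Euler characteristic}\label{sec:lp}

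In this section, we fix $p\in(1,\infty)$ with conjugate exponent $p'$, and prove the following result.

\begin{theorem}\label{thm:index}
Let $\Gamma$ be a countable group that admits Bott families. Then every exact sequence \eqref{eq:complex} over $F^p_\lambda(\Gamma)$ satisfies $\sum_k(-1)^kr_k=0$.
\end{theorem}

Direct sums of $\ell^p$-spaces carry the $\ell^p$-norm. We say that a complex of normed spaces is \emph{$K$-exact} if every cocycle $z$ has a primitive $y$, that is, a solution of $dy=z$, with $\|y\|\leq K\|z\|$. By the open mapping theorem, \eqref{eq:complex} is $K_0$-exact for some $K_0$.

If the spaces of a $K$-exact complex are complete and uniformly convex, then each cocycle $z$ has a unique primitive $\sigma(z)$ of least norm. The map $\sigma$ is continuous, since the nearest point projection onto a closed subspace of a uniformly convex Banach space is continuous. It is in general not linear, but it satisfies
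\begin{equation}\label{eq:sigma}
d\sigma(z)=z,\qquad \|\sigma(z)\|\leq K\|z\|,\qquad\sigma(\zeta z)=\zeta\sigma(z)\quad(\zeta\in\C).
\end{equation}

\subsection{A Marcinkiewicz--Zygmund inequality for exact complexes}
For a finite set $I$ and a finite dimensional Hilbert space $H$, consider the mixed norm space
\[
\M=\ell^p(\Gamma\times I,H).
\]
It is uniformly convex. Matrices over $F^p_\lambda(\Gamma)$ act on powers of $\M$ by convolution in the first variable, and commute with the operators on $H$. Let $c_p$ be the $L^p$-norm of a standard complex Gaussian variable.

The first part of the next lemma is the classical inequality. The second part uses the boundedness of the Gaussian projection on $L^p$, that is, the $K$-convexity of $\ell^p$ in the sense of \cite{MP}.

\begin{lemma}\label{lem:MZ}
The following hold for all $I$ and $H$.
\begin{enumerate}
\item The norm of a matrix over $F^p_\lambda(\Gamma)$ on powers of $\M$ is at most its norm on powers of $\ell^p(\Gamma)$.
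\item If \eqref{eq:complex} is $K_0$-exact, then the complex $(\M^{r_k},d)$ is $c_pc_{p'}K_0$-exact.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing from $\ell^p(\Gamma)$ to $\ell^p(\Gamma\times I)$ takes an $\ell^p$-sum of copies, and changes neither the norms nor $K_0$. Write $H=\C^N$, and let $g_1,\dots,g_N$ be independent standard complex Gaussian variables. An element $z\in\M^r$ is a tuple $(z_1,\dots,z_N)$ of elements of $\ell^p(\Gamma\times I)^r$. Put $\widehat z=\sum_lg_lz_l$. At each coordinate $x$, the variable $\widehat z(x)$ is Gaussian with variance $\|z(x)\|_H^2$. Hence
\begin{equation}\label{eq:gauss}
\E\|\widehat z\|^p=c_p^p\|z\|^p.
\end{equation}
Since $\widehat{az}=a\widehat z$ for every matrix $a$ over $F^p_\lambda(\Gamma)$, this proves (1).

Now let $z$ be a cocycle. Then $\widehat z$ is a random cocycle with scalar coefficients. Put $w=\sigma(\widehat z)$ and $y_l=\E(\overline{g_l}\,w)$. We have $dy_l=\E(\overline{g_l}\,\widehat z)=z_l$, so $y=(y_1,\dots,y_N)$ is a primitive of $z$. For each coordinate $x$ and each unit vector $v\in\C^N$, H\"older's inequality gives
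\[
\Bigl|\sum_l\overline{v_l}\,y_l(x)\Bigr|=\Bigl|\E\Bigl(\overline{\textstyle\sum_lv_lg_l}\;w(x)\Bigr)\Bigr|\leq c_{p'}\bigl(\E|w(x)|^p\bigr)^{1/p}.
\]
Take the supremum over $v$, raise to the power $p$, and sum over $x$. By \eqref{eq:sigma} and \eqref{eq:gauss},
\[
\|y\|^p\leq c_{p'}^p\,\E\|w\|^p\leq c_{p'}^pK_0^p\,\E\|\widehat z\|^p=(c_pc_{p'}K_0)^p\|z\|^p.\qedhere
\]
\end{proof}

\subsection{Idempotents that almost commute with a differential}
The following proposition is the main new step. What matters is that its constant does not depend on the dimensions or on the norms of the spaces involved.

\begin{proposition}\label{prop:BU}
Let $K,D\geq1$ and $m\in\N$, and put
\[
L=K(1+KD),\qquad \delta_0=(4L^2)^{-(m+2)}.
\]
Let $0\to W^0\to\cdots\to W^m\to0$ be a $K$-exact complex of finite dimensional, strictly convex, complex normed spaces, with $\|d\|\leq D$ in each degree. Let $(Q_t)_{t\in T}$ be a continuous family of idempotents on each $W^k$, parametrized by a closed manifold $T$. Suppose that, for some $\delta<\delta_0$,
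\[
\|Q_t\|\leq2\quad\text{and}\quad\|Q_td-dQ_t\|\leq\delta
\]
in each degree and for all $t$. Then the vector bundles $QW^k$ over $T$ satisfy
\[
\sum_k(-1)^k\ch(QW^k)=0.
\]
\end{proposition}

\begin{proof}
Set $W^k=0$ for $k<0$ and $k>m$. For $x\in W^k$, the vector $x-\sigma(dx)$ is a cocycle, and we define
\[
h(x)=\sigma(x-\sigma(dx))\in W^{k-1}.
\]
The map $h$ is continuous, commutes with complex scalars, and satisfies
\begin{equation}\label{eq:h}
\|h(x)\|\leq L\|x\|,\qquad dh(x)=x-\sigma(dx).
\end{equation}
Let $V$ and $V'$ be the sums of the bundles $QW^k$ over the even and the odd degrees, in either order. Define a continuous fiberwise map $\Theta\colon V\to V'$ by
\[
\Theta\Bigl(\sum_kx_k\Bigr)=\sum_kQ_t\bigl(dx_{k-2}+h(x_k)\bigr),\qquad x_k\in Q_tW^k,
\]
where $k$ runs over the integers of the chosen parity. This map also commutes with complex scalars.

We claim that $\Theta(x)=0$ only if $x=0$. Suppose that $\Theta(x)=0$, write $Q=Q_t$, and put
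\[
\nu=\max_k\|x_k\|,\qquad y_k=dx_{k-2}+h(x_k).
\]
Then $Qy_k=0$ and $\|y_k\|\leq2L\nu$. The equation $Qy_{k+2}=0$ gives
\[
dx_k=dQx_k=-Qh(x_{k+2})+(dQ-Qd)x_k,
\]
and therefore
\begin{equation}\label{eq:dx}
\|dx_k\|\leq2L\|x_{k+2}\|+\delta\nu.
\end{equation}
On the other hand, $dy_k=x_k-\sigma(dx_k)$ by \eqref{eq:h}. Applying $Q$ and using $Qy_k=0$, we obtain
\[
x_k=(Qd-dQ)y_k+Q\sigma(dx_k).
\]
Together with \eqref{eq:dx}, this yields
\[
\|x_k\|\leq2L\delta\nu+2L\|dx_k\|\leq4L^2\|x_{k+2}\|+4L\delta\nu.
\]
Since $x_k=0$ for $k>m$, descending induction gives
\[
\nu\leq4L\delta\nu\sum_{l=0}^m(4L^2)^l\leq\frac{\delta}{\delta_0}\,\nu.
\]
Thus $\nu=0$, as claimed.

We may assume that $T$ is connected. To a bundle $V$ of rank $n$ we attach the monic polynomial
\[
c_V(\xi)=\sum_{i=0}^nc_i(V)\xi^{n-i}\in H^{\mathrm{even}}(T)[\xi].
\]
Suppose that $n>0$, and let $\mathcal L$ be the tautological line bundle over the projective bundle $\mathbb P(V)$. The restriction of $\Theta$ to each complex line is linear and nonzero. So $\Theta$ defines a nowhere vanishing section of $\mathcal L^*\otimes V'$. The top Chern class of this bundle is $c_{V'}(\xi)$, where $\xi=c_1(\mathcal L^*)$, and it must vanish. By the projective bundle theorem,
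\[
H^{\mathrm{even}}(\mathbb P(V))=H^{\mathrm{even}}(T)[\xi]/(c_V(\xi)).
\]
Hence $c_V$ divides $c_{V'}$. This is also true if $n=0$. Exchanging the parities shows that $c_{V'}$ divides $c_V$. Both polynomials are monic, so they coincide. Thus $V$ and $V'$ have the same rank and the same Chern classes, and hence the same Chern character.
\end{proof}

\subsection{Twisting by a Bott family}
In this subsection, we turn an $(S,\varepsilon)$-Bott family $(T,\wt T,F)$ into a family of idempotents on a fixed mixed norm space, and compute its index.

Let $M=\dim T$, and let $\mathsf c_0,\dots,\mathsf c_M$ be anticommuting self-adjoint unitaries on a Hilbert space $H$ of dimension $2^{M/2}$. The Bott projection
\[
\beta(v)=\frac12\Bigl(1+\sum_lv_l\mathsf c_l\Bigr),\qquad v\in\sph^M,
\]
satisfies $\|\beta(v)-\beta(w)\|=|v-w|/2$ and $\langle\ch\beta,[\sph^M]\rangle=\pm1$. We write $\beta_F=\beta\circ F$ and $\beta_*=\beta(*)$.

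Choose a finite partition of unity $(\theta_i)_{i\in I}$ on $T$, and sections $x_i$ of $\wt T$ defined near the supports of the $\theta_i$. Let $\M=\ell^p(\Gamma\times I,H)$. For $t\in T$, let $\wt T_t$ be the fiber over $t$, and define
\begin{align*}
\iota_t&\colon\ell^p(\wt T_t,H)\to\M,&(\iota_tf)(g,i)&=\theta_i(t)^{1/p}f(gx_i(t)),\\
\varrho_t&\colon\M\to\ell^p(\wt T_t,H),&(\varrho_tf)(x)&=\sum_{(g,i)\,:\,gx_i(t)=x}\theta_i(t)^{1/p'}f(g,i).
\end{align*}
Terms with $\theta_i(t)=0$ are understood to be zero. The map $\iota_t$ is an isometry, $\varrho_t$ is a contraction by H\"older's inequality, and $\varrho_t\iota_t=1$. Both maps commute with the left translations $\lambda_s$ and with $\beta_*$. Letting $\beta_F$ act on $\ell^p(\wt T_t,H)$ by multiplication, we put
\begin{equation}\label{eq:Q}
Q_t=\beta_*+\iota_t(\beta_F-\beta_*)\varrho_t=\iota_t\beta_F\varrho_t+\beta_*(1-\iota_t\varrho_t).
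\end{equation}
The second expression shows that $Q_t$ is an idempotent. The first one, with condition (3) of Definition \ref{def:bott}, shows that
\begin{equation}\label{eq:Qest}
\|Q_t\|\leq2,\qquad\|Q_t\lambda_s-\lambda_sQ_t\|\leq\varepsilon\quad(s\in S).
\end{equation}

Since $F=*$ outside a compact set, there is a finite set $J\subset\Gamma\times I$ such that the matrix of $Q_t-\beta_*$ is supported in $J\times J$ for all $t$. Its entries are continuous in $t$. The finite dimensional space $\M_J=\ell^p(J,H)$ is invariant under $Q_t$ and $\beta_*$, and we define
\[
\ind(F)=[Q\M_J]-[\beta_*\M_J]\in K^0(T).
\]

\begin{lemma}\label{lem:index}
We have $\langle\ch\ind(F),[T]\rangle=\pm\deg F$.
\end{lemma}

\begin{proof}
The definition of $\ind(F)$ uses only condition (1) of Definition \ref{def:bott}. The class does not change when $J$ is enlarged, or when $F$ is deformed by a homotopy that equals $*$ outside a fixed compact set. By transversality, we may therefore assume that $F=*$ outside the interiors of finitely many small closed discs in $\wt T$. After an isotopy, these discs project homeomorphically onto disjoint discs in $T$. Then $F$ descends to a map $\overline F\colon T\to\sph^M$, equal to $*$ outside those discs, with $\deg\overline F=\deg F$.

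Outside the discs we have $Q_t=\beta_*$. Let $t$ lie in one of them, and let $x$ be its lift to the corresponding disc in $\wt T$. For $J$ large enough, on $\M_J=\ell^p(J)\otimes H$ we have
\[
Q_t=1\otimes\beta_*+R_t\otimes\bigl(\beta(\overline F(t))-\beta_*\bigr).
\]
Here $R_t$ is the rank one idempotent obtained by composing the scalar version of $\varrho_t$, the projection onto the coordinate $x$, and the scalar version of $\iota_t$. Rank one idempotents on $\ell^p(J)$ form a path connected space, and the discs are disjoint and contractible. So we can deform $R_t$ to a single idempotent independent of $t$. This deforms $Q$ through continuous families of idempotents, because $\overline F=*$ on the boundaries of the discs. It follows that $\ind(F)=\overline F^{\,*}([\beta]-[\beta_*])$, which gives the formula.
\end{proof}

\subsection{Proofs of the main results}
We now combine the three preceding subsections. The passage to a finite dimensional subcomplex below is similar to Segal's construction of the index of a family of Fredholm complexes \cite{Segal}, except that we must keep control of the exactness constant.

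\begin{proof}[Proof of Theorem \ref{thm:index}]
Suppose that \eqref{eq:complex} is $K_0$-exact, where $K_0\geq1$. Put $K_1=c_pc_{p'}K_0$, and let $D\geq1$ bound the norms of the differentials. Let $\delta_0$ be the constant of Proposition \ref{prop:BU} for $m$, $K=2K_1$ and $D$.

Choose matrices $d'$ over $\C\Gamma$ with $\|d-d'\|\leq\delta_0/16$ in each degree. Let $S\subset\Gamma$ be a finite set containing the supports of their entries, and let $C\geq1$ bound the sum of the absolute values of all their coefficients. Take an $(S,\varepsilon)$-Bott family with $\varepsilon=\delta_0/(4C)$, and let $\M$, $J$ and $Q_t$ be as in the previous subsection. We let $Q_t$ and $\beta_*$ act diagonally on each $\M^{r_k}$. By Lemma \ref{lem:MZ}, the complex $(\M^{r_k},d)$ is $K_1$-exact and its differentials have norm at most $D$. By the same lemma and \eqref{eq:Qest},
\begin{equation}\label{eq:comm}
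\|Q_td-dQ_t\|\leq C\varepsilon+4\cdot\frac{\delta_0}{16}=\frac{\delta_0}{2}.
\end{equation}

We construct a finite dimensional, $2K_1$-exact subcomplex $W^k\subset\M^{r_k}$ that contains $\M_J^{r_k}$ and is invariant under $\beta_*$. The spaces
\[
W_0^k=\M_J^{r_k}+d\,\M_J^{r_{k-1}}
\]
form a finite dimensional $\beta_*$-invariant subcomplex. Put $W^m=W^m_0$, and suppose that $W^k$ has been chosen for some $k\geq1$. Take a finite $\frac12$-net $z_1,\dots,z_N$ in the unit sphere of $W^k\cap\ker d$, and primitives $y_l\in\M^{r_{k-1}}$ of the $z_l$ with $\|y_l\|\leq K_1$. Define
\[
W^{k-1}=W_0^{k-1}+\operatorname{span}\{y_l,\ \beta_*y_l:1\leq l\leq N\}.
\]
This space is invariant under $\beta_*$, and $dW^{k-1}\subset W^k$. By successive approximation, every cocycle $z\in W^k$ is a sum $\sum_{i\geq0}a_iz_{l_i}$ with $|a_i|\leq2^{-i}\|z\|$. Then $\sum_ia_iy_{l_i}\in W^{k-1}$ is a primitive of $z$ of norm at most $2K_1\|z\|$. In degree $0$ there are no nonzero cocycles. This completes the construction.

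The range of $Q_t-\beta_*$ lies in $\M_J^{r_k}$, so $Q_t$ preserves $W^k$. In view of \eqref{eq:Qest} and \eqref{eq:comm}, Proposition \ref{prop:BU} applies and gives
\begin{equation}\label{eq:chzero}
\sum_k(-1)^k\ch(QW^k)=0.
\end{equation}
The space $W^k$ is the direct sum of $\M_J^{r_k}$ and the subspace of those of its elements that vanish on $J$. The second summand is invariant under $\beta_*$, and $Q_t=\beta_*$ on it. Hence
\[
[QW^k]=r_k\ind(F)+[\beta_*W^k]\quad\text{in }K^0(T).
\]
The last term is a trivial bundle, and $\dim T>0$. Evaluating \eqref{eq:chzero} on $[T]$ and using Lemma \ref{lem:index}, we find
\[
\deg F\cdot\sum_k(-1)^kr_k=0.
\]
Since $\deg F\neq0$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:complex} and \ref{thm:main}]
Theorem \ref{thm:complex} is the combination of Theorems \ref{thm:bott} and \ref{thm:index}. For Theorem \ref{thm:main}, let $r_k$ be the number of $k$-cells of $X$. A choice of lifts of these cells identifies the $\ell^p$-cochains of degree $k$ on $\wt X$ with $\ell^p(\Gamma)^{r_k}$, in such a way that the coboundary is left convolution by a matrix over $\Z\Gamma$. If $\ell^pH^*(\wt X)=0$, this complex is exact. Then $\chi(X)=\sum_k(-1)^kr_k=0$ by Theorem \ref{thm:complex}.
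\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For a cover of a closed triangulated Riemannian manifold, $L^p$-de Rham cohomology is isomorphic to simplicial $\ell^p$-cohomology \cite{GKS}. The first assertion of (1) is therefore case (b) of Theorem \ref{thm:main}. A symmetric space of noncompact type covers a closed manifold \cite{Borel}. By the Hirzebruch proportionality principle, this manifold has nonzero Euler characteristic when the ranks of $G$ and $K$ agree. This gives the second assertion.

Each group $\Gamma$ in (2) has a subgroup $\Gamma_0$ of finite index with a finite classifying space $X$. We have $\chi(X)\neq0$, by \cite{HZ} for mapping class groups and by \cite{BV} for $\mathrm{Out}(F_n)$. As recalled in the introduction, $\Gamma_0$ satisfies (a). By Shapiro's lemma,
\[
H^*(\Gamma,\ell^p(\Gamma))\cong H^*(\Gamma_0,\ell^p(\Gamma_0))\cong\ell^pH^*(\wt X),
\]
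where $\wt X$ is the universal cover. The last group is nonzero by Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ambrozie} C.-G. Ambrozie, \emph{The Euler characteristic is stable under compact perturbations}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem{Atiyah} M. F. Atiyah, \emph{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976).

\bibitem{BGH} M. Bestvina, V. Guirardel and C. Horbez, \emph{Boundary amenability of $\mathrm{Out}(F_N)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{Borel} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963).

\bibitem{BV} M. Borinsky and K. Vogtmann, \emph{The Euler characteristic of $\mathrm{Out}(F_n)$}, Comment. Math. Helv. 95 (2020).

\bibitem{BP} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

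\bibitem{BR} M. Bourdon and B. R\'emy, \emph{Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups}, J. \'Ec. polytech. Math. 10 (2023).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Group cohomology with Lipschitz control and higher signatures}, Geom. Funct. Anal. 3 (1993).

\bibitem{Dodziuk} J. Dodziuk, \emph{de Rham--Hodge theory for $L^2$-cohomology of infinite coverings}, Topology 16 (1977).

\bibitem{Dold} A. Dold, \emph{Parametrized Borsuk--Ulam theorems}, Comment. Math. Helv. 63 (1988).

\bibitem{Dra} A. Dranishnikov, \emph{On hypersphericity of manifolds with finite asymptotic dimension}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem{FW} M. Farber and S. Weinberger, \emph{On the zero-in-the-spectrum conjecture}, Ann. of Math. 154 (2001).

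\bibitem{GKS} V. Gol'dshtein, V. Kuz'minov and I. Shvedov, \emph{De Rham isomorphism of the $L_p$-cohomology of noncompact Riemannian manifolds}, Siberian Math. J. 29 (1988).

\bibitem{Gournay} A. Gournay, \emph{A dynamical approach to von Neumann dimension}, Discrete Contin. Dyn. Syst. 26 (2010).

\bibitem{Gromov93} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{Gromov99} M. Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps I}, Math. Phys. Anal. Geom. 2 (1999).

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. Inst. Hautes \'Etudes Sci. 101 (2005).

\bibitem{Ham} U. Hamenst\"adt, \emph{Geometry of the mapping class groups I: Boundary amenability}, Invent. Math. 175 (2009).

\bibitem{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the moduli space of curves}, Invent. Math. 85 (1986).

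\bibitem{Hayes} B. Hayes, \emph{An $l^p$-version of von Neumann dimension for Banach space representations of sofic groups}, J. Funct. Anal. 266 (2014).

\bibitem{KY} G. Kasparov and G. Yu, \emph{The Novikov conjecture and geometry of Banach spaces}, Geom. Topol. 16 (2012).

\bibitem{LiaoYu} B. Liao and G. Yu, \emph{$K$-theory of group Banach algebras and Banach property RD}, arXiv:1708.01982.

\bibitem{Lott} J. Lott, \emph{The zero-in-the-spectrum question}, Enseign. Math. 42 (1996).

\bibitem{MP} B. Maurey and G. Pisier, \emph{S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach}, Studia Math. 58 (1976).

\bibitem{Nowak} P. Nowak, \emph{On coarse embeddability into $\ell_p$-spaces and a conjecture of Dranishnikov}, Fund. Math. 189 (2006).

\bibitem{Ozawa} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. 330 (2000).

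\bibitem{Pansu} P. Pansu, \emph{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. 83 (2008).

\bibitem{PansuSurvey} P. Pansu, \emph{$L^p$-cohomology of symmetric spaces}, in: Geometry, analysis and topology of discrete groups, Adv. Lect. Math. 6, International Press, 2008.

\bibitem{Roe} J. Roe, \emph{Hyperbolic groups have finite asymptotic dimension}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem{Segal} G. Segal, \emph{Fredholm complexes}, Quart. J. Math. Oxford 21 (1970).

\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002).

\bibitem{WXYZ} J. Wang, Z. Xie, G. Yu and B. Zhu, \emph{$\ell^p$-coarse Baum--Connes conjecture for $\ell^q$-coarse embeddable spaces}, arXiv preprint, November 2024.

\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000).

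\end{thebibliography}

\end{document}
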